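# Fibrations and birational automorphisms of smooth Fano hypersurfaces of higher index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $r\ge1$, and let $X$ be any smooth complex hypersurface of Fano index $r$ and sufficiently large dimension. We prove that a rational fibration on $X$ with uniruled fibres has base of dimension at most $r-1$, as conjectured by Pukhlikov. A fibration with base of dimension greater than $r$ has fibres of general type. Both bounds are sharp. We also prove that $\operatorname{Bir}(X)=\operatorname{Aut}(X)$.

## 1. Introduction

Local inequalities such as those of Corti and Cheltsov [Ch] are used to determine the fibrations and birational automorphisms of Fano varieties. The basic test case is a smooth hypersurface $X\subset\mathbb P^{n+1}$ of degree $d$, with $-K_X=rH$ and $r=n+2-d\ge1$. The following was known.

* For $r=1$ and $n\ge3$, every smooth $X$ is birationally superrigid. This line of work runs from Iskovskikh–Manin [IM] to de Fernex [dF1]; see also [Zh].
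* For $r=2$, $n\ge14$ and $X$ *general*, Pukhlikov [Pu] proved that all rationally connected fibrations are pencils of hyperplane sections and that $\operatorname{Bir}X=\operatorname{Aut}X$.
* For higher index there are results for *very general* $X$ of large degree. Such an $X$ is not a conic bundle [Ko, Fi], has large fibering genus [CCJS], and has no nontrivial birational automorphism of finite order [CJS].

There has also been much recent progress on rationality itself, by degeneration and by quantum cohomology; see for instance [BBPZ, CCKKM].

Pukhlikov conjectured [Pu, Conjecture 1] that on every smooth $X$ with $[(n+5)/2]\le d\le n$, the base of a rationally connected fibration has dimension at most $r-1$. See also [dF2, Problem 14]. We prove this for every index in large dimension.

**Theorem 1.** *For every $r\ge1$ there is $n_0(r)$ such that every smooth hypersurface $X$ of index $r$ and dimension $n\ge n_0(r)$ has the following properties.*

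*(a) Let $X\dashrightarrow S$ be a dominant rational map whose general fibre $Z\subset X$ is irreducible of positive dimension. If $\dim S>r$, then $Z$ is of general type. If $\dim S=r$, then $Z$ is either of general type or a linear section of $X$ with canonical singularities and trivial canonical class.*

*(b) Every birational automorphism of $X$ is linear. In particular $\operatorname{Bir}X=\operatorname{Aut}X$ is finite.*

Consequently every Mori fibre space birational to $X$ has base of dimension at most $r-1$. Moreover $X$ is not ruled and has no structure of conic bundle, del Pezzo fibration or elliptic fibration. General linear projections to $\mathbb P^{r-1}$ and $\mathbb P^r$ show that (a) is sharp.

We do not compute $n_0(r)$, and we do not classify the fibrations with $\dim S=r-1$. Pukhlikov's conjecture also predicts that the rationally connected ones are linear projections. That clause is false for $r\ge3$. In general coordinates put $t=x_1/x_0$ and consider
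$$X\dashrightarrow\mathbb P^1\times\mathbb P^{r-2},\qquad x\mapsto\big(t,\ [x_2+tx_3:\dots:x_{2r-2}+tx_{2r-1}]\big).$$
The general fibres are smooth Fano linear sections. Their spans have in common only a subspace of codimension $2r$, whereas for a linear projection this codimension would be $r$.

**Method.** A movable curve class in the fibres defines a height on $\mathbb C(X)$. On projective space, a slope inequality in the style of Bost and Bogomolov–McQuillan controls the functions of small height. We transfer this to $X$ in two steps. Proposition 5.1 replaces a function of arbitrary degree by one of bounded degree along suitable subvarieties. A new local inequality, Lemma 2.2, shows that such a function extends to projective space with the same height.

### Conventions

Put $N=n+1$, $\mathbb P=\mathbb P^N$ and $X=\{f=0\}$. We argue with a sequence of potential counterexamples with $r$ fixed and $n\to\infty$. As in [ESS], we fix a nonprincipal ultrafilter. All objects depend on $n$, and statements hold for almost all $n$. The terms *bounded*, $O(1)$ and $o(1)$ refer to the ultrafilter, and *unbounded* means tending to infinity.

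A subvariety of $\mathbb P$ is **bounded** if its codimension and degree are bounded. A subvariety of $X$ is **moderate** if its codimension is bounded and its degree is $O(d)$. By the Lefschetz theorem, a subvariety of $X$ of codimension less than $n/2$ has degree divisible by $d$. Hence

$$X\text{ contains no bounded subvariety.}\tag{1.1}$$

Normalization is denoted by $^\nu$. The degree of a rational function is the degree of its polar divisor on the normalization. Sections 2–5 hold over any algebraically closed field of characteristic zero.

Besides standard facts on multiplier ideals and vanishing [La], we use the following results.

* **[AH]** Given $\eta,s,e$, any $s$ forms of degree at most $e$ whose nontrivial homogeneous linear combinations all have sufficiently large strength define a complete intersection that is regular in codimension $\eta$. The strength of a form is the least number of products of lower-degree forms that sum to it.
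* **[Su, Proposition 2.1]** On a smooth complete intersection of codimension $s$, an effective cycle of class $aH^k$ has multiplicity at most $a$ along every subvariety of dimension at least $ks$.
* **[dFEM]** An ideal of multiplicity $e$, primary to a smooth point of a $k$-fold, has log canonical threshold at least $k/e^{1/k}$.
* **[EM]** If $Y$ is a normal local complete intersection of codimension $s$ in a smooth variety $X$, then $(Y,\mathfrak b^t)$ and $(X,I_Y^s\mathfrak b^t)$ have the same minimal log discrepancies along proper closed subsets of $Y$.
* **[FH]** If $\Delta\ge0$ and $Z$ is a log canonical centre of $(X,\Delta)$, then $(K_X+\Delta)|_{Z^\nu}-K_{Z^\nu}$ has nonnegative degree. The pair need only be log canonical at the generic point of $Z$.
* **[PT], [PS]** Let $g:W\to B$ be a surjective morphism of projective varieties, with $W$ smooth and $(W,\Delta)$ klt, and let $L$ be a line bundle. If $B$ is smooth and $L\sim_{\mathbb Q}\Delta$, then $\det g_*(K_{W/B}+L)$ is pseudoeffective. If $L\sim_{\mathbb Q}p(K_W+\Delta)$ and $\mathcal O_B(1)$ is very ample, then $g_*L\otimes\mathcal O_B(p(\dim B+1))$ is globally generated.
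* **[BDPP], [GKP], [CP]** On a projective manifold, the movable curve classes are dual to the pseudoeffective divisors. With respect to such a class, Harder–Narasimhan filtrations exist and are compatible with reflexive tensor products. A foliation with $\mu_{\min}>0$ has algebraic leaves.

We also use that, in a smooth family, the multiplicity of a linear system at any point of a general fibre equals the multiplicity of its restriction to that fibre [La, §5.2].

## 2. Two local inequalities

Let $v$ be a divisorial valuation of a function field $K$, with ring $O$ and uniformizer $\tau$. The valuation of a vector is the minimum over its entries.

For a subfield $k\supset\mathbb C$, let $D_k$ be the module of $k$-derivations $D$ with $v(D\varphi)\ge v(\varphi)$ for all $\varphi$. These are the logarithmic vector fields killing $k$. The module $D_k$ has a commuting basis $D_i$, dual to suitable forms $d\log\varphi_i$. The **Taylor map** $\varphi\mapsto\exp(\sum z_iD_i)\varphi$ is a $k$-algebra homomorphism $K\to K[[z]]$ that sends $\varphi$ into $\varphi\cdot O[[z]]^\times$.

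The **log order** of a differential form is the least valuation of its values on $D_{\mathbb C}$, or on $D_k$ for a relative form. In characteristic zero, logarithmic derivations extend to larger function fields, so log orders are unchanged by field extension.

Let $x\in O^N$, with $K$ algebraic over $k(x)$. For a subvariety of $\mathbb P$, we take for $x$ the coordinates of a standard affine chart meeting the centre of $v$. Let $\rho_1\ge\rho_2\ge\cdots$ be the valuations of the elementary divisors of the map $D_k\to O^N$, $D\mapsto Dx$. Put
$$\hat A_k(v)=\sum_i\rho_i,\qquad\beta_k(v)=\sum_{i\ge2}\rho_i.$$
Enlarging $k$ replaces $D_k$ by a saturated submodule, so it does not increase any $\rho_i$. If $v$ is trivial on $k$, then $\rho_1\ge v(\tau)$. On a smooth variety, $\hat A_{\mathbb C}(v)$ is the log discrepancy $A(v)$.

For $\sigma>0$ define the **ball valuation** on $\mathbb C(\mathbb P)$ by
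$$v^\sigma(G)=\min_\gamma\big(v(\partial^\gamma G(x))+\sigma|\gamma|\big)$$
for polynomials $G$. It is induced, through $x+u$, by the Gauss valuation of $K(u_1,\dots,u_N)$ with $v(u_i)=\sigma$. If $v$ lives on a subvariety of codimension $c$, evaluating the volume form on $D_{\mathbb C}$ and the fields $u_i\partial_{u_i}$ gives
$$A_{\mathbb P}(v^\sigma)\le\hat A_{\mathbb C}(v)+c\sigma.\tag{2.1}$$

We also need an elementary fact about nonzero vectors $\nu,g$ and a number $p>0$.

**(2.2)** If $v(g\cdot\eta)\ge v(g)+p$ for all integral $\eta$ with $\nu\cdot\eta=0$, then $v(\nu-\lambda g)\ge v(\nu)+p$ for some $\lambda$ with $v(\lambda)=v(\nu)-v(g)$.

In the next two lemmas, $\operatorname{trdeg}(K/k)=N-O(1)$ and the $o(1)$ terms are uniform in $v$. The first lemma is a relative variant of [dFEM].

**Lemma 2.1.** *Let $\mathfrak a\subset(k\cap O)[T_1,\dots,T_N]$ be generated in degree at most $D=O(n)$. Suppose the zero locus of its reduction has codimension at least $j$, where $n/4\le j\le N$. Then*
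$$\min_{g\in\mathfrak a}v(g(x))\le(1+o(1))\,\frac Dj\,\beta_k(v).$$

*Proof.* Normalize $v(\tau)=1$, and assume the left side $\sigma$ is positive. In general coordinates, projection to the last $N-j$ coordinates is finite on the zero locus. Adjoin those coordinates of $x$ to $k$ and substitute them. We now have $j$ variables, and there are $g_1,\dots,g_j\in\mathfrak a$ of degree at most $D$ whose reductions have finitely many common zeros.

Put $R=\hat O[[T-x]]$. By Bézout and Nakayama, $R/(g)^p$ is generated over $\hat O$ by $D^j\binom{p+j-1}{j}$ elements.

Write $l+1=\operatorname{trdeg}(K/k)$, so that $j-O(1)\le l<j$. The Taylor map gives $x(z)\in O[[z]]^j$ with $g_i(x(z))\equiv0\bmod\tau^\sigma$. After linear changes over $O$,
$$x_i(z)-x_i=\tau^{\rho_i}z_i+(\text{higher order terms})\qquad(i\le l+1).$$
Set $z_1=0$. Substitution gives a map $R/(g)^p\to(O/\tau^{p\sigma})[[z_2,\dots,z_{l+1}]]$. The lowest-order terms of the images of monomials show that its image has length at least
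$$\sum_{\gamma\in\mathbb N^l}(p\sigma-\rho\cdot\gamma)_+\ \ge\ \frac{(p\sigma)^{l+1}}{(l+1)!\,\rho_2\cdots\rho_{l+1}}.$$
That length is at most $p\sigma D^j(p+j)^j/j!$. Take $p=j^2$ and apply the arithmetic–geometric mean inequality. We get $\sigma^l\le3(\beta_k/l)^lD^jp^{j-l}$, which proves the lemma. ∎

**Lemma 2.2.** *Work in the chart $x_0=1$. Let $G=(G_1,\dots,G_N)$ be polynomials of bounded degree. Suppose their coefficients have valuation at least $-L$, where $L\ge0$, and lie in a subfield of $K$ of bounded transcendence degree over $k$. Then*
$$v\big(\nabla f(x)-G(x)\big)\le(1+o(1))\,\beta_k(v)+o(1)\,L.$$

*Proof.* Let $\sigma$ be the left side and $e=\max\deg G_i$. Pass to the homogeneous coordinates $x=(1,x_1,\dots,x_N)$, and let $G_0$ be the constant $\partial_0f(x)$. We may assume $L$ is rational. In a finite extension of $K$, choose $\theta$ with $v(\theta)=L/(d-1-e)$. Adjoin $\theta$ and the coefficients of all the $G_i$ to $k$.

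The polynomials
$$g_i(T)=\partial_if(T)-\theta^{d-1}G_i(T/\theta)\qquad(0\le i\le N)$$
have integral coefficients and leading forms $\partial_if$. Since $X$ is smooth, their reductions have finitely many common zeros. Lemma 2.1 in $N+1$ variables, applied at the point $\theta x$, gives
$$\sigma+(d-1)v(\theta)\le(1+o(1))\,\frac{d-1}{N+1}\,\big(\beta_k(v)+(N+1)v(\theta)\big).$$
The terms in $v(\theta)$ cancel up to $o(1)L$. ∎

## 3. Bounded and moderate subvarieties

### Nice systems

A bounded list $y=(y_0,\dots,y_s)$ of forms of bounded degrees $e_i$ is **nice** if it defines a complete intersection $\Lambda$ whose singular locus has unbounded codimension. We then call $\Lambda\cap X$ a **good complete intersection**.

Its singular locus also has unbounded codimension. Indeed, in a general linear section of any bounded dimension, $\Lambda$ is smooth. On the locus where it is tangent to $X$ we have $\nabla f=\sum\lambda_i\nabla y_i$. The $\lambda_i$ are sections of the ample bundles $\mathcal O(d-e_i)$ with no common zero, so this locus has dimension at most $s$.

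Any bounded list of forms of bounded degree lies in $\mathbb C[y]$ for some nice $y$. To see this, whenever a homogeneous linear combination has bounded strength, replace one of the forms involved by the lower-degree factors. The process terminates, and [AH] applies. Prescribed independent linear forms can be kept as members of $y$.

For nice $y$, the rings $\mathbb C[x]$ and $\mathbb C[x]/(f)$ are free over $\mathbb C[y]$. Each geometric fibre of $y$, on $\mathbb A^{N+1}$ or on the cone over $X$, has a projective closure whose hyperplane section at infinity is $\Lambda$ or $\Lambda\cap X$. These fibres are therefore integral and normal, and their units are constant.

A bounded variety $V$ is a component of the zero set of boundedly many forms of bounded degree. So its ideal is extended from a prime $\mathfrak p\subset\mathbb C[y]$ for some nice $y$. We say that $V$ and $V\cap X$ are **defined over $y$**. Put $Q=\mathbb C[y]/\mathfrak p$ and $B_0=\operatorname{Proj}Q$. The description of the fibres gives the following.

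* $F=V\cap X$ is integral, with coordinate ring $\bigoplus_\gamma Qz_\gamma$. Here the $z_\gamma$ lift a homogeneous basis of the coordinate ring of $\Lambda\cap X$.
* The normalizations of the cones over $V$ and $F$ are obtained by base change to $Q^\nu$. In particular, $X$ cuts out $F^\nu$ on $V^\nu$.
* Prime divisors of $B_0^\nu$ pull back to prime divisors of $V^\nu$ and $F^\nu$. Define the **normalized degree** of a divisor as its degree divided by the degree of the variety carrying it. By comparing Hilbert series, it is the same on all three varieties.

If $V$ has dimension $m$, codimension $q$ and geometric sectional genus $g$, then
$$(K_{V^\nu}+(N+1)H)\cdot H^{m-1}=2g-2+(q+2)\deg V=O(1).\tag{3.1}$$

### Extension from $X$ to $\mathbb P$

**Lemma 3.1.** *If $Z\subset X$ has codimension $k$ and dimension $m>k$, then $K_{Z^\nu}\cdot H^{m-1}\ge(k-r)\deg Z$.*

*Proof.* Let $\mathcal N$ be the quotient of $T_X|_{Z^\nu}$ by the saturation of $T_{Z^\nu}$. In codimension one, $K_{Z^\nu}\ge K_X+\det\mathcal N$.

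A constant vector $\xi\in H^0(T_{\mathbb P}(-1))$ is tangent to $X$ along the polar divisor $\{\partial_\xi f=0\}$. These divisors form a free subsystem of $|(d-1)H|$. On the intersection of $k$ general polars with $Z^\nu$, the product $\xi_1\wedge\dots\wedge\xi_k$ is a section of $\det\mathcal N(-k)$. It is nonzero on every component, because the incidence variety of points and $k$-tuples of tangent vectors is irreducible. Hence $(\det\mathcal N-kH)\cdot H^{m-1}\ge0$. ∎

**Lemma 3.2.** *Every moderate $Z\subset X$ equals $V\cap X$ for a bounded $V$.*

*Proof.* Assume $Z\ne X$ and put $\delta=\deg Z$. By Lemma 3.1, a general curve section of $Z^\nu$ has $2g-2\ge(d-3)\delta$. Castelnuovo's bound $2g(h^0(iH)-2)\le(i\delta)^2$ gives $h^0(iH)\le Ci^2$ on this curve, with $C$ bounded and independent of $i$. By the restriction sequences, a general threefold section has $h^0(iH)\le C'i^4$.

Project $Z$ generically to a variety $\bar Z$ of codimension two. For a general linear space $\Pi$ of dimension $5$, the estimate shows that $\bar Z\cap\Pi$ lies on an irreducible hypersurface of $\Pi$ of bounded degree. The same follows in dimensions $4$ and $3$. This hypersurface is unique because $\delta\ge d$, so it is compatible with general hyperplane sections.

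Fix a general $\Pi_0\cong\mathbb P^3$ and a general vector $p$ in its cone. For general $x$, let $G_x$ be the equation on $\langle\Pi_0,x\rangle$ with $G_x(p)=1$. The rational function $G(x)=G_x(x)$ is a polynomial on every general $\langle\Pi_0,x,x'\rangle$. It is therefore a form of bounded degree, and it vanishes on $\bar Z$.

Now let $V\supset Z$ be bounded, with $\dim V\ge\dim Z+2$. A general projection is dominant on $V$, so the resulting form $G$ does not vanish on $V$. Starting from $\mathbb P$ and cutting down repeatedly, we reach a bounded $V\supset Z$ with $\dim V=\dim Z+1$. Since $V\cap X$ is integral, it equals $Z$. ∎

**Corollary 3.3.** *Let $V$ be bounded. Restriction is a bijection from the rational functions of bounded degree on $V$ to those of degree $O(d)$ on $V\cap X$. It multiplies degrees by $d$.*

*Proof.* Given a nonzero function of either kind, choose $y$ over which $V$ and the zeros and poles of the function are defined. The function is a unit on the generic fibre of $y$, so it lies in $\mathbb C(B_0)$. This gives the extension and the statement on degrees. Injectivity follows from (1.1). ∎

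A **bounded field** is a subfield $k\subset\mathbb C(\mathbb P)$, algebraically closed in $\mathbb C(\mathbb P)$, whose generic fibre $V\subset\mathbb P_k$ is bounded.

**Lemma 3.4.** *A bounded field $k$ embeds in $\mathbb C(X)$ by restriction, and $\mathbb C(X)=k(V\cap X)$. A rational map from $\mathbb P$ to a projective space given by elements of $k$ is defined at the generic point of every prime divisor of $X$.*

*Proof.* Let $B$ be any normal projective model of $k$ that maps to the Chow variety. Let $\mathcal V\to B$ be the normalized universal family. The morphism $\pi:\mathcal V\to\mathbb P$ is birational.

A prime divisor of $\mathcal V$ that does not dominate $B$ is swept out by components of fibres. By (1.1) it does not map into $X$. This proves the first statement.

A $\pi$-exceptional divisor that dominates $B$ lies in $K_{\mathcal V/\mathbb P}$. By (3.1) its trace on a general fibre has bounded degree, so it does not map into $X$ either. The exceptional locus of $\pi$ has pure codimension one, so its image contains no divisor of $X$. ∎

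## 4. Singularities on good complete intersections

**Lemma 4.1.** *Let $U$ be a linear system of forms of degree at most $a$ on a good complete intersection $Y$, and fix $\varepsilon>0$. Suppose $\{\operatorname{mult}U\ge\varepsilon a\}\subset Y_{\rm reg}$ has bounded codimension. Then $\operatorname{mult}_ZU\ge\varepsilon a/2$ for some moderate $Z\subset Y$.*

*Proof.* We adapt the argument of Faltings' product theorem, differentiating only along polar divisors. Let $k$ be the codimension of the locus, and put $\delta=\varepsilon a/2k$. By the pigeonhole principle, for some $\eta\in[\varepsilon a/2,\varepsilon a]$ there is a component $Z$ of $\{\operatorname{mult}\ge\eta\}$, of codimension $c\le k$, with $\operatorname{mult}_ZU\ge\eta+\delta$.

To bound $\deg Z$, pass to a general linear section of dimension $2k+1$. Now $Y$ is a smooth divisor in a smooth complete intersection $\Lambda$, and $T_\Lambda(u)$ is globally generated for some bounded $u$. For $\xi\in H^0(T_\Lambda(u))$, the divisors $P_\xi=\{\xi f=0\}$ form a free system of degree $d+u$ on $Y$. The field $\xi$ is tangent to $Y$ along $P_\xi$.

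For $i\le c$ we construct general polars $P_1,\dots,P_i$ and an effective cycle of codimension $i$ in $P_1\cap\dots\cap P_i$. This cycle has degree $O(ad)^i\deg Y$ and multiplicity at least $\delta^i$ along the irreducible variety $Z_i=Z\cap P_1\cap\dots\cap P_i$. For $i=0$ it is $Y$.

Let $i<c$, and let $\Gamma$ be a component of the cycle containing $Z_i$. Then $\Gamma\ne Z_i$, so $\mu=\operatorname{mult}_\Gamma U<\eta$. Choose $g\in U$ with multiplicity $\mu$ along $\Gamma$. For general $\xi$, the leading form $(d^\mu g)(\xi,\dots,\xi)$ is a section of degree $O(a)$ on $\Gamma\cap P_\xi$. As in Lemma 3.1, it is nonzero on every component. Locally it is the restriction of a $\mu$-th derivative of $g$, so it vanishes to order at least $\delta$ along $Z_i\cap P_\xi$. Taking these zero cycles gives the next cycle.

At $i=c$ we obtain $\delta^c(d+u)^c\deg Z\le O(ad)^c\deg Y$. Hence $\deg Z=O(d)$. ∎

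Let $w$ be a trivial or divisorial valuation of a function field $k'$ of bounded transcendence degree. Let $\mathcal Y\subset X\times\operatorname{Spec}O_w$ be cut out by $s$ forms whose reductions define, geometrically, a good complete intersection $\bar Y$. Let $v$ be a divisorial valuation on $\mathcal Y$ extending $w$.

Write $\hat A=\hat A_{k'}(v)$, and let $A'$ be the log order of a local generator of $\omega_{\mathcal Y/O_w}$. Then $A'=\hat A-v(\mathfrak j)\le\hat A$, where $\mathfrak j$ is the relative Jacobian ideal.

**Lemma 4.2.** *Let $U'$ be a system of forms of degree $a'$ on $\mathcal Y$, not all zero on $\bar Y$. Let $t\ge0$, with $t$ and $ta'$ bounded. If $\{t\operatorname{mult}U'\ge1\}$ has unbounded codimension in $\bar Y$, then*
$$t\,v(U')\le A'+9\hat A.$$
*In all cases, $A'\ge-9\hat A$ and $v(U')\le20a'\hat A$.*

*Proof.* We first show that a component $Z$ of the non-klt locus of $(\bar Y,tU')$ has codimension at least $n/4$. By hypothesis its codimension is unbounded. Let $\mathfrak b$ be the ideal on $X$ generated by $U'$ and $I_{\bar Y}$. By [EM], near the generic point of $Z$ the pair $(X,I_{\bar Y}^s\mathfrak b^t)$ is log canonical off $Z$, and its minimal log discrepancy at that point is at most $0$. After scaling the pair down if necessary, $Z$ is a log canonical centre of a boundary of bounded degree. By [FH] and Lemma 3.1, $Z$ cannot have unbounded codimension less than $n/4$.

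Let $J$ be the multiplier ideal of $(\mathcal Y,(1-\eta)\bar Y+tU')$ for small $\eta>0$, where the term $\bar Y$ is omitted if $w$ is trivial. By inversion of adjunction, $J$ is trivial along the klt locus of $(\bar Y,tU')$. By Nadel vanishing and Castelnuovo–Mumford regularity, $J(2n)$ is globally generated. Lemma 2.1 gives $v(J)\le9\hat A$. The defining inequality for multiplier ideals, with $\eta\to0$, now gives $tv(U')-A'\le9\hat A$.

For the last statement take $t=0$ and, when $a'>0$, take $t=1/(2a')$. The hypothesis holds for the latter value by [Su], applied to general linear sections of large bounded dimension. ∎

**Lemma 4.3.** *Let $w$ be trivial, and write $Y=\bar Y$. There is a closed subset of $Y$ of bounded dimension such that $\hat A\le2A'$ whenever the centre of $v$ is not contained in it.*

*Proof.* Work over the algebraic closure of $k'$. Let $g_1,\dots,g_s$ define $Y$ in $X$, and put $u=\sum\deg g_i$. Regard $\mathfrak j$ as an ideal on $\mathbb P$ containing $I_Y$. Fix an integer $k$. We claim that the locus where $\operatorname{lct}_x\mathfrak j<k/u$ has bounded dimension.

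Take $ks$ general constant vectors $\xi_{l,i}$. Their polars cut out a smooth complete intersection $X'\subset X$. For $l\le k$, let $G_l$ be the product of $\det(\xi_{l,i}g_j)$ with a general form of degree $s$, plus a general element of $(I_Y)_u$. Then $G_l\in\mathfrak j\mathcal O_{X'}$.

At a point $x\notin\operatorname{Sing}Y$, the equations $G_l(x)=0$ impose $k$ independent conditions on the choices for which $x\in X'$. Since $\operatorname{Sing}Y$ has unbounded codimension, the $G_l$ meet properly on $X'$.

If the claim failed, [Su] would give a point of the bad locus where this intersection has multiplicity at most $u^k$. On a general $k$-dimensional slice through that point, [dFEM] gives $\operatorname{lct}\ge k/u$. Restriction does not increase log canonical thresholds, so this is a contradiction.

Now let $\sigma=v(\mathfrak j)>0$, with the centre of $v$ not in the bad locus. We have $v^\sigma(\mathfrak j)\ge\sigma$. So (2.1) gives $k\sigma/u\le\hat A+(s+1)\sigma$. With $k=(s+3)u$ this says $\sigma\le\hat A/2$. ∎

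## 5. Approximating a pencil

In this section the degree $M$ and the size of $\mathcal S$ need not be bounded.

**Proposition 5.1.** *Let $V$ be bounded and $F=V\cap X$. Let $U$ be a pencil of forms of degree $M$ on $F$, whose fixed divisor is supported on boundedly many moderate subvarieties. Let $\mathcal S$ be a finite set of divisorial valuations of $F$, and fix an integer $T\ge1$.*

*Then there are a bounded rational number $t>0$ and a linear system of rational sections of $2K_F+(\lceil tM\rceil+2r+2)H$ with the following properties.*

1. *The sections are regular wherever $V$ is smooth and transverse to $X$.*
2. *Their log order at each $v\in\mathcal S$ is at least $t\,v(U)-40\hat A_{\mathbb C}(v)$.*
3. *The moving part has normalized degree at least $T$.*

*Proof.* Let $a$ be the normalized degree of the moving part of $U$. Degrees of divisors on $F$ are divisible by $d$, so $a\ge1/\deg V$. Put $\varepsilon=1/(20T^2)$.

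**Step 1: notation.** Choose general linear forms $y_0,y_1$. All centres of $\mathcal S$ meet the chart $y_0\ne0$, and $\Gamma_\infty=F\cap\{y_0=0\}$ is a reduced prime divisor.

Consider nice systems $y$, containing $y_0$ and $y_1$, over which $V$ and the fixed components of $U$ are defined. Write the members of $U$ as $\sum c_\gamma z_\gamma$. Let $\mathfrak c\subset Q$ be the ideal generated by all these coefficients, and let $l=l(y)$ be its least degree.

The fixed divisor of $U$ is the pullback of the divisorial part of $\mathfrak c$ on $B_0^\nu$, which therefore has normalized degree $M-a$. Hence $M-a\le l\le M$. Put $a'=M-l\le a$.

The chart $B^\circ=\{y_0\ne0\}\subset B_0$ has coordinates $b_i=y_i/y_0^{e_i}$. Over $b\in B^\circ$ lies the good complete intersection $Y_b=X\cap\{y_i=b_iy_0^{e_i}\}$. On it, $U'=U/y_0^l$ consists of forms of degree $a'$.

**Step 2: choice of $y$.** We claim that $y$ can be chosen so that

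$$\{\operatorname{mult}U'\ge\varepsilon a\}\text{ has unbounded codimension in the general }Y_b.\tag{5.1}$$

First, there is a bounded $J$ such that no effective divisor of normalized degree at most $2a$ on $B_0^\nu$ has multiplicity at least $\varepsilon a/4$ at $J$ general points. To see this, specialize the points to a general zero-dimensional complete intersection of very ample divisors of bounded degree $j>8/\varepsilon$. Intersecting with a general complete intersection curve through these points bounds the common multiplicity by $2a/j$.

Suppose (5.1) fails. For $J$ general points $b$, Lemma 4.1 gives moderate $Z_b\subset Y_b$ along which $U'$ has multiplicity at least $\varepsilon a/2$. By Lemma 3.2 these $Z_b$ are all defined over a nice $y'$ with $\mathbb C[y']\supset\mathbb C[y]$. A general point $z$ of the cone over $X\cap\{y'=0\}$ lies on all of them, and is a smooth point of $\{f=y=0\}$.

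Complete $y$ to local coordinates $(y,\zeta)$ on the cone over $X$ at $z$. A member of $U$ expands as $\sum c_{i,\gamma}\zeta^\gamma$, with $c_{i,\gamma}\in\mathfrak c$ of degree $i$. The corresponding member of $U'$ is
$$\sum c_{i,\gamma}(b)\,y_0^{\,i-l}\zeta^\gamma.$$
Suppose $i+|\gamma|<l+\varepsilon a/4$. Multiplicities on a general fibre agree with those on the total space, so $c_{i,\gamma}$ vanishes to order at least $\varepsilon a/4$ at each of the $J$ points. After removing the fixed part, its divisor has normalized degree $i-(M-a)\le2a$. Hence $c_{i,\gamma}=0$.

Now take local coordinates $(y',\zeta')$. Give each $y'_i$ its degree as weight, and give $\zeta'$ weight one. Since $z$ is general, the weighted order of $U$ at $z$ is $l(y')$. The term $c_{i,\gamma}\zeta^\gamma$ has order at least $i+|\gamma|$. Thus $l(y')\ge l(y)+\varepsilon a/4$. This can happen at most $4/\varepsilon$ times, which proves the claim.

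**Step 3: residues.** For $v\in\mathcal S$ put $\hat A=\hat A_{\mathbb C}(v)$. Let $w$ be the restriction of $v$ to $k'=\mathbb C(B_0)$, and let $\iota$ be its least positive value. Base change the fibres of $F$, or of $V$, to $O_w$. Let $\bar v$ be the multiple of the order along the closed fibre that extends $w$. If $w$ is trivial, take $\iota=0$ and $\bar v$ trivial.

In the chart $y_0=1$ we have $\bar v\le v$ on polynomials over $k'$. Lemma 4.2 gives
$$v(U)-\bar v(U)\le20a'\hat A,\qquad A'\ge-9\hat A.\tag{5.2}$$

Let $\mathcal D$ be a rational multiple of a linear system on $V^\nu$, of class $DH$. On a log resolution $\tilde V$, let $Z$ be its fixed part, and consider
$$K_{\tilde V}+(\lceil D\rceil+\dim V+1)H-\lfloor Z\rfloor.\tag{5.3}$$
By vanishing and regularity, the direct image of this bundle on $V$ is globally generated. Let $\Theta$ be a general section. The residue of $\Theta/f$, written $\operatorname{Res}\Theta$, is a nonzero rational section of $K_F+(\lceil D\rceil+r-\operatorname{codim}V)H$. It satisfies (1).

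In the chart $y_0=1$, the section $\Theta$ is the product of a rational top form on $B_0$, the standard relative volume form and a polynomial over $k'$. Comparing with its log order at $\bar v$ shows that
$$\operatorname{Res}\Theta\text{ has log order at least }\bar v(\mathcal D)+A'\text{ at }v.\tag{5.4}$$

Let $\Theta_0$ be a general section for $\mathcal D=0$. If $w$ is nontrivial, its log order at $\bar v$ is positive, hence at least $\iota$. So in all cases
$$\operatorname{Res}\Theta_0\text{ has log order at least }\iota-9\hat A\text{ at }v.\tag{5.5}$$
Below, we multiply by a power of $y_0$ when needed to reach the stated degree.

**Step 4: the case $a'\le a/T$.** Put $t=T/a$. Let $\mathcal D$ be $t$ times the degree $M$ part of the ideal generated by $\mathfrak c$ on $V$. Then $\bar v(\mathcal D)=t\bar v(U)$, and the moving part of $\mathcal D$ has normalized degree $T$. By (5.2), (5.4) and (5.5), the sections $\operatorname{Res}\Theta\cdot\operatorname{Res}\Theta_0$ satisfy (2).

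The system (5.3) has no fixed divisor on $V^\nu$. Its degree is bounded, by (3.1) and the hypothesis on the fixed divisor. Its normalized degree is at least $T$, because $K+2H$ has nonnegative degree on a curve section. Corollary 3.3 gives (3).

**Step 5: the case $a'>a/T$.** Put $t=T^2/a$. We will construct an effective $\mathbb Q$-divisor $\mathcal D$ with $D=\lceil tl\rceil+2$ such that
$$\bar v(\mathcal D)\ge t\,v(U)-A'-\iota-9\hat A\qquad(v\in\mathcal S).\tag{5.6}$$
This suffices: multiply one section $\operatorname{Res}\Theta\cdot\operatorname{Res}\Theta_0$ by all forms of degree $\lfloor ta'\rfloor\ge T$. When $w$ is trivial, (5.6) already follows from (5.1) and Lemma 4.2.

*Most sections lie in the multiplier ideal.* Let $Y$ be the generic fibre. By (5.1) and Lemmas 4.2 and 4.3, every valuation $v$ on $Y$ whose centre is not contained in a certain set of bounded dimension satisfies
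$$t\,v(U')\le\tfrac1{20}\big(A'+9\hat A_{k'}(v)\big)\le\tfrac{19}{20}A'.$$
So the multiplier ideal $J$ of $(Y,tU')$ has cosupport of bounded dimension $c$.

By Nadel vanishing there is a bounded $e_0$ such that, for $e\ge e_0$, the number $h^0((\mathcal O_Y/J)(e))$ is a polynomial in $e$ of degree at most $c$ and is at most $h^0(\mathcal O_Y(e))$. For bounded $e$ the latter is $(1+o(1))n^e/e!$. Interpolating from $c+1$ earlier values, we find for a sufficiently large bounded $e$ that
$$R:=h^0(J(e))=(1-o(1))\,h^0(\mathcal O_Y(e)).$$

*A pseudoeffective determinant.* Let $B\to B_0$ be a resolution on which all the nontrivial $w$ are divisors. Let $g:W'\to B$ be a log resolution of $F$, $U$ and $G=\operatorname{div}y_0$, on which all the $v$ and the nontrivial $\bar v$ are divisors. Let $Z'$ be the fixed divisor of $U$ on $W'$. Put $e_Y=\sum_{i\ge1}e_i$ and $j=e+\lceil tl\rceil-e_Y+r$. We may assume $j>tM+1$. By [PT], the sheaf
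$$\mathcal E=g_*\Big(K_{W'/B}+jH-\big\lfloor tZ'+(\lceil tl\rceil-tl)G\big\rfloor\Big)$$
has pseudoeffective determinant. Its generic fibre is $H^0(J(e))$.

In the chart $y_0=1$, a section of $\mathcal E$ is $\psi$ times the standard relative volume form, where $\psi=\sum_{\deg z_\gamma\le e}c_\gamma z_\gamma$ and $c_\gamma\in k'$. A nonzero $R\times R$ minor of these coefficients identifies $\det\mathcal E$ with $\mathcal O_B(-\Xi)$ for a divisor $\Xi$. We now bound $\Xi$ from below.

*Divisors of $B_0^\nu$.* Along the prime divisors over $B^\circ$ we have $\Xi\ge0$. Along $\Gamma_\infty$, the relative volume form has order $e_Y+1-r$ by homogeneity. So $\psi$ has a pole of order at most $e+\lceil tl\rceil+1$ there, and $c_\gamma$ has a pole of order at most $\lceil tl\rceil+1+e-\deg z_\gamma$. Only $o(R)$ of the $z_\gamma$ have degree less than $e$. Hence the coefficient of $\Xi$ along $\{y_0=0\}$ is at least $-R(\lceil tl\rceil+1+o(1))$.

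*The valuations $w$.* Let $v\in\mathcal S$ have nontrivial $w$. Every $\psi$ in the stalk $\mathcal E_w$ satisfies
$$\bar v(\psi)\ge\lambda_0:=t\bar v(U)-\iota,\qquad v(\psi)\ge\lambda_1:=t\,v(U)-A'-\iota.$$
By (5.2), $\lambda_1-\lambda_0\le O(\hat A)$.

At most $\sqrt n$ of the numbers $\rho_i$ relative to $k'$ exceed $\hat A/\sqrt n$. So there is a set $I$ of $N-O(\sqrt n)$ affine coordinates, with dual $k'$-derivations that lower $v$ by at most $\hat A/\sqrt n$. Differentiating at most $e$ times shows that
$$\bar v(\psi)\ge v(\psi)-e\hat A/\sqrt n\qquad\text{for }\psi\in k'[x_I]_{\le e}.$$
These polynomials meet $\mathcal E_w$ in a direct summand of rank $(1-o(1))R$. Extending a basis of this summand to a basis of $\mathcal E_w$ gives $w(\Xi)\ge R(\lambda_1-o(\hat A))$.

*Conclusion.* The divisor $-\Xi/R$ is pseudoeffective. Adding a small positive multiple of the pullback of $\{y_0=0\}$ makes it big. So there are an integer $p>0$ and a function $c\in k'$ with three properties. It is regular on the normalization of $B^\circ$. Its pole along $\{y_0=0\}$ has order at most $p(\lceil tl\rceil+2)$. Finally, $w(c)\ge p(\lambda_1-\hat A)$ for each $v\in\mathcal S$ with nontrivial $w$.

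Regard $c$ as a section of $\mathcal O(p(\lceil tl\rceil+2))$ on $V^\nu$. Then $\mathcal D=\frac1p\operatorname{div}c$ satisfies (5.6). ∎

## 6. Functions of small height

Put $K=\mathbb C(X)$. Let $W\to X$ be birational, with $W$ smooth and projective. Denote its exceptional divisors by $E_i$ and their valuations by $v_i$. Let $\alpha$ be a movable curve class on $W$ with
$$H\cdot\alpha=1,\qquad c:=K_{W/X}\cdot\alpha=O(1).$$
We may replace $W$ by a higher model and $\alpha$ by its pullback.

Give the valuation $v$ of a prime divisor $\Gamma\subset W$ the weight $e_v=\Gamma\cdot\alpha\ge0$, and write $e_i=e_{v_i}$. These weights satisfy the product formula. Moreover $\sum e_i\le c$ and $\sum e_iA(v_i)\le2c$.

The **height** of a nonzero vector $a$ over $K$ is $h(a)=-\sum_ve_v\,v(a)$. We put $h(\varphi)=h(1,\varphi)$. A bounded field has **bounded height** if the Chow coordinates of its generic fibre do.

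**Theorem 6.1.** *There is a bounded field of bounded height that contains every $\varphi\in K$ with $h(\varphi)=o(1)$.*

We begin with some notation. Let $k$ be a bounded field of bounded height, with generic fibre $V$ of dimension $m$ and codimension $q$. Choose general coordinates. For $1\le j\le q$, let $f_j(x_0,\dots,x_m,x_{m+j})$ be the equation of the corresponding projection of $V$. Its coefficients have bounded height. By (1.1), $\partial_{m+j}f_j$ does not vanish at the generic point $x$ of $X$.

At each $v$, scale $x$ and the $f_j$ to be primitive and put $\delta_v=\sum_jv(\partial_{m+j}f_j(x))\ge0$. The product formula gives
$$\sum_ve_v\delta_v=O(1).\tag{6.1}$$

### A first-order inequality

Let $k_1\subset k$ be a subfield with transcendence basis $\varphi_1,\dots,\varphi_p$. Put
$$\kappa(k_1)=\sum_ve_v\operatorname{ord}_v(d\varphi_1\wedge\dots\wedge d\varphi_p),$$
using ordinary orders of vanishing on $W$. Then $\kappa(k_1)\ge-2\sum h(\varphi_i)$.

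Regard the $\varphi_i$ as functions on $\mathbb P$. Let $\gamma(k_1)\ge0$ be the height of the Plücker vector of their homogeneous gradients at $x$.

**Lemma 6.2.** $\kappa(k_1)+p+\gamma(k_1)\le c+o(1)$.

*Proof.* Fix $v$. Let $\mathcal U\subset\Omega_{\mathbb P}\otimes K$ be the span of the $d\varphi_i$, and let $\omega$ be a primitive generator of $\bigwedge^p\mathcal U$. Let $o_v$ be the log order of $\omega|_W$, and put $\sigma_v=\max_{u\in\mathcal U}v(df-u)$.

The lattice $D_{\mathbb C}$ has colength $A(v)$ in $T_X\otimes O$. The map from $T_X\otimes O$ to the dual lattice of $\mathcal U$ has cokernel of length $\sigma_v$. Its kernel contains $D_{k_1}$ with colength $\hat A_{k_1}(v)$. Therefore
$$o_v=A(v)-\hat A_{k_1}(v)+\sigma_v.\tag{6.2}$$

An integral $u\in\mathcal U$ has the form $\sum\mu_j\,df_j$ with $v(\mu_j)\ge-\delta_v$. So Lemma 2.2 gives $\sigma_v\le(1+o(1))\beta_{k_1}(v)+o(1)\delta_v$. Note that $\beta_{k_1}(v)\le A(v)-1$.

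If $v$ is trivial on $k_1$, then $\beta_{k_1}\le\hat A_{k_1}-1$. If it is not, the ordinary order of $\omega|_W$ is $o_v-1$. In both cases
$$\operatorname{ord}_v(\omega|_W)\le(1+o(1))(A(v)-1)+o(1)\delta_v.$$
The weighted sum of the left side is $\kappa(k_1)+p+\gamma(k_1)$. Now apply (6.1). ∎

### Moving $\alpha$ off $X$

A **thickening** is a list $\mathbf s$ of positive integers $s_i$ with $\sum e_is_i=O(1)$. On a log resolution $\tilde{\mathbb P}\to\mathbb P$ extracting the ball valuations $v_i^{s_i}$, define a curve class $\alpha_{\mathbf s}$ by
$$H\cdot\alpha_{\mathbf s}=1,\qquad E\cdot\alpha_{\mathbf s}=\sum_ie_i\,v_i^{s_i}(E)\quad\text{for exceptional }E.$$
This class is movable. Indeed, $v_i^{s_i}(G)\le v_i(G|_X)$ for every form $G$, and the strict transform of $X$ has degree $d-\sum e_is_i>0$.

Let $h_{\mathbf s}$ be the resulting height on $\mathbb C(\mathbb P)$. Define $\kappa_{\mathbf s}(k)$ like $\kappa(k)$, but on $\tilde{\mathbb P}$ and with log orders at the exceptional divisors. Expanding a regular form in powers of $u$ at $x+u$ shows that its log order at $v^\sigma$ is nondecreasing in $\sigma$, and is at most the log order of its restriction at $v$. Hence
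$$h(a|_X)\le h_{\mathbf s}(a),\qquad\kappa_{\mathbf s}(k)\le\kappa_{\mathbf s'}(k)\le\kappa(k)+c\quad\text{for }\mathbf s\le\mathbf s'.\tag{6.3}$$

**Lemma 6.3.** *There is a thickening $\mathbf s$, depending only on $k$ and $\alpha$, with the following property. If $\varphi\in\mathbb C(\mathbb P)=k(V)$ has bounded degree on $V$, then $h_{\mathbf s'}(\varphi)=h(\varphi|_X)$ for every thickening $\mathbf s'\ge\mathbf s$.*

*Proof.* Fix $v=v_i$, and write $A=A(v)$, $\delta=\delta_v$ and $\sigma=4(A+\delta)$. Work in the chart $x_0=1$, and put $x'=(x_1,\dots,x_m)$.

Write $df=\nu+\sum\mu_jdf_j$, with $\nu$ a combination of $dx_1,\dots,dx_m$. Then $v(\mu_j)\ge-\delta$ and $v(\nu)\ge-\delta$. Lemma 2.2 gives $v(\nu)\le2A+\delta$.

We claim that every $G\in k[x']$ of bounded degree satisfies
$$v(\nabla G(x'))\ge v(G(x'))-\sigma.\tag{6.4}$$
By induction on the degree, the coefficients of $\nabla G$ have valuation at least $v(\nabla G)-O(\sigma)$. An integral vector $\eta$ with $\nu\cdot\eta=0$ lifts to a $k$-derivation of $K$ that lowers $v$ by at most $A+\delta$.

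Put $p=v(G)-v(\nabla G)-A-\delta$, and assume $p>0$. By (2.2), $v(\nu-\lambda\nabla G)\ge p-\delta$ for some $\lambda$, and the coefficients of $\lambda\nabla G$ have valuation at least $-O(\sigma)$. Lemma 2.2 gives $p-\delta\le A+o(\sigma)$, which proves (6.4).

Choose a coordinate vector $\eta$ with $v(\nu\cdot\eta)=v(\nu)$. By Hensel's lemma, the segment $x'+\tau^{\sigma+1}u\eta$ lifts to a formal arc $x(u)\in O[[u]]^N$ on $V$. By (6.4), every nonzero $G$ of bounded degree becomes a unit of the normal ring $O[[u]][1/\tau]$ along this arc.

Assume $\varphi\ne0$. Projecting its poles and zeros gives such polynomials $G_1,G_2$ for which $\varphi G_1$ and $\varphi^{-1}G_2$ are integral over $k[x']$. Hence $\varphi(x(u))\in\varphi(x)\,O[[u]]^\times$.

Apply the Taylor map of $D_{\mathbb C}$ to the coefficients of $x(u)$. This gives $\Phi(z,u)\in O[[z,u]]^N$ such that $\varphi(\Phi)\in\varphi(x)\,O[[z,u]]^\times$, where $\varphi$ is now regarded as a function on $\mathbb P$. The Jacobian of $\Phi$ at the origin has valuation $j=A+\sigma+1+v(\nu)=O(A+\delta)$. By the inverse function theorem, for $s>2j$ the formal ball $x+\tau^s\zeta$ factors through $\Phi$. So $\varphi$ is a unit of $O[[\zeta]][1/\tau]$.

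Write $\varphi=g_1/g_0$ with coprime forms on $\mathbb P$. By flatness they remain coprime in this ring, so both are units. Thus $v^s(g_0)=v(g_0)$ and $v^s(g_1)=v(g_1)$. Put $s_i=2j+1$. By (6.1) this defines a thickening.

Finally, $k(\varphi)$ lies in a bounded field. By Lemma 3.4, $g_0$ and $g_1$ have no common divisor on $X$. So both heights equal $\deg g_0-\sum e_iv_i(g_0,g_1)$. ∎

### A slope inequality

Fix a thickening. Let $\mathcal T$ be the tangent sheaf of $\tilde{\mathbb P}$, logarithmic along the exceptional divisor. Degrees and slopes refer to $\alpha_{\mathbf s}$. By (2.1), $\deg\mathcal T\ge N-O(1)$. By the Euler sequence,
$$\deg\mathcal F\le\operatorname{rank}\mathcal F+1\quad\text{for every subsheaf }\mathcal F\subset\mathcal T.\tag{6.5}$$

**Lemma 6.4.** *Let $\mathcal G\subset\mathcal T$ be a saturated involutive subsheaf of rank $m=N-O(1)$, with $\mu_{\min}\ge1/2$ and $\deg\mathcal G\ge m-O(1)$. Then its field of first integrals is a bounded field of bounded height. There is a bounded $C$ such that, on its generic fibre $V$,*
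$$\deg_V\varphi\le C\exp\big(2h_{\mathbf s}(\varphi)\big)\qquad\text{for all }\varphi\in\mathbb C(\mathbb P).$$

*Proof.* The leaves are algebraic by [CP]. Let $\mu_1,\dots,\mu_m$ be the slopes of $\mathcal G$, with multiplicity. By (6.5), $\sum|\mu_i-1|=O(1)$. Since every $\mu_i\ge1/2$, the product $\prod\mu_i$ is bounded away from zero.

Pass to a model on which $\varphi$ and the map to the Hilbert scheme of leaves are morphisms. Let $D$ be the moving part of the pencil of $\varphi$. Put $L=H+D/m$ and $\ell=L\cdot\alpha_{\mathbf s}=1+h_{\mathbf s}(\varphi)/m$.

For divisible $p$, let $\mathcal E_p$ be the torsion-free quotient of $H^0(pL)\otimes\mathcal O$ whose general fibre consists of the restrictions of sections to the leaf through the point. Then $\deg\mathcal E_p\ge0$.

Filter $\mathcal E_p$ by order of vanishing at the point along the leaf. The $j$-th graded piece embeds in $(\operatorname{Sym}^j\mathcal G)^*\otimes\mathcal O(pL)$. The slopes of that sheaf are $p\ell-a\cdot\mu$, for $a\in\mathbb N^m$ with $|a|=j$. Therefore
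$$\deg\mathcal E_p+\frac pm\operatorname{rank}\mathcal E_p\le\sum_{a\in\mathbb N^m}\Big(p\ell+\frac pm-a\cdot\mu\Big)_+.$$
Let $p\to\infty$ with $n$ fixed. This gives
$$\limsup_p\frac{(m+1)!\deg\mathcal E_p}{p^{m+1}}+L^m\cdot V\le\frac{(\ell+1/m)^{m+1}}{\prod\mu_i}\le C\exp\big(2h_{\mathbf s}(\varphi)\big).$$
We have $L^m\cdot V\ge\deg V+\deg_V\varphi$, which gives both degree bounds. For $D=0$, the first term is the height $h_{\mathbf s}$ of the Chow coordinates, by the Knudsen–Mumford expansion [KM]. Now apply (6.3). ∎

### Proof of Theorem 6.1

Call a bounded field $k$ of bounded height **small** if $\kappa_{\mathbf s}(k)\ge-q/2$ for some thickening $\mathbf s$, where $q=\operatorname{trdeg}k$. The field $\mathbb C$ is small. By Lemma 6.2 and (6.3), a small field has $q\le4c+1$. Choose a small $k$ with $q$ maximal, and enlarge $\mathbf s$ so that Lemma 6.3 applies.

Let $\mathcal T_k\subset\mathcal T$ be the subsheaf killing $k$. It has degree $\deg\mathcal T+\kappa_{\mathbf s}(k)$. Let $\mathcal G$ be the part of its Harder–Narasimhan filtration with slopes at least $1/2$, and let $q'$ be the corank of $\mathcal G$ in $\mathcal T$.

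The bracket $\bigwedge^2\mathcal G\to\mathcal T_k/\mathcal G$ vanishes for slope reasons. Also $\deg\mathcal G\ge\deg\mathcal T-q'/2$, so $q'$ is bounded by (6.5). By Lemma 6.4, $\mathcal G$ defines a small field. Maximality forces $\mathcal G=\mathcal T_k$.

Put $F=V\cap X$. Combining Corollary 3.3 with Lemmas 6.3 and 6.4, we obtain a bounded $C$ such that
$$\deg_F\psi\le Cd\exp(2h(\psi))\quad\text{for all }\psi\in K\text{ with }\deg_F\psi=O(d).\tag{6.6}$$
The extension of $\psi$ to $V$ used here is unique, hence defined over $k$. The constant $C$ does not depend on the implied bound in $O(d)$.

Suppose now that $h(\varphi)=o(1)$ and $\varphi\notin k$. Then $\varphi$ is nonconstant on the geometrically integral variety $F$. Let $U$ be the pencil of forms on $X$, of degree $M$ and without fixed divisor, that defines $\varphi$. Choose $W$ to be a log resolution of $U$ on which the Chow map $g:W\to B$ is a morphism.

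The restriction of $K_{W/X}$ to the generic fibre of $g$ has degree $O(d)$, by adjunction and (3.1). The fixed components of $U|_F$ lie in this divisor. So Proposition 5.1 applies over $\bar k$, with $\mathcal S$ the set of components of the $E_i$ on the geometric generic fibre, and with any fixed $T$.

By Lemma 3.4 and generic smoothness, the resulting sections are regular at all prime divisors outside $\mathcal S$. Along $E_i$ their ordinary order is at least $t\,v_i(U)-42A(v_i)$. The coefficient of $E_i$ in $K_{W/X}$ is at least $A(v_i)/2$. Multiplying by the canonical section of $84K_{W/X}$ therefore gives sections, on the geometric generic fibre, of
$$L=86K_{W/X}+(\lceil tM\rceil+2)H-\sum_i\lfloor t\,v_i(U)\rfloor E_i.$$
So the moving part of $|L|$ on that fibre has degree at least $Td$. It also has degree $O(d)$, because the proof of Proposition 5.1 gives $ta\le T^2$.

The class $MH-\sum v_i(U)E_i$ is free. Hence $L\sim_{\mathbb Q}86(K_W+\Delta)$ for a klt boundary $\Delta$. By [PS], the global sections of
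$$L'=L+86(q+1)\,g^*\mathcal O_B(1)$$
span the sections on the generic fibre.

Let $\psi$ be the ratio of two general sections of $L'$. Then $Td\le\deg_F\psi=O(d)$, and
$$h(\psi)\le L'\cdot\alpha\le87c+3+t\,h(\varphi)+86(q+1)\,g^*\mathcal O_B(1)\cdot\alpha.$$
Since $t\,h(\varphi)=o(1)$, this has a bound independent of $T$. For large $T$ this contradicts (6.6). ∎

## 7. Proof of Theorem 1

Theorem 6.1 and Lemma 6.2 give the following. Let $p$ be bounded, and let $k_1\subset K$ have a transcendence basis of $p$ functions of height $o(1)$. Then $k_1\subset k$ and
$$p+\gamma(k_1)\le r+K_W\cdot\alpha+o(1).\tag{7.1}$$

### Part (a)

Suppose that $\dim S\ge r$ and that $Z$ is not of general type. Resolve the map to a morphism $W\to S$ with $S$ projective, and let $D$ be the pullback of an ample divisor.

No divisor $K_W+jD$ is big. So there are movable classes $\alpha_j$ with $H\cdot\alpha_j=1$ and $(K_W+jD)\cdot\alpha_j\le0$. Since $H$ is big, they have a limit point $\alpha$. It satisfies $K_W\cdot\alpha\le0$ and $D\cdot\alpha=0$.

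Every function in $k_1=\mathbb C(S)$ has height zero. By (7.1), $\dim S=r$ and $\gamma(k_1)=o(1)$. So the ratios of the Plücker coordinates that define $\gamma(k_1)$ have height $o(1)$. By (7.1) again they are algebraic over $k_1$, and hence lie in $k_1$.

The span of the gradients is therefore defined over $k_1$. By Euler's identity, the generic fibre $Z$ lies in a linear space $\Pi$ of codimension $r$ defined over $k_1$. Thus $Z=X\cap\Pi$. This is a normal hypersurface in $\Pi$ with trivial canonical class.

It remains to show that $Z$ is canonical. If not, some divisorial valuation $v$ of $K$, trivial on $k_1$, has log discrepancy at most $0$ over $Z$. Put $\hat A=\hat A_{k_1}(v)\ge1$. In the notation of (6.2), this log discrepancy is $\hat A-\sigma_v$. So $\sigma_v\ge\hat A$ and $o_v\ge A(v)\ge\hat A$. Lemma 2.2 gives $\sigma_v\le(1+o(1))(\hat A-\rho_1)$, so $\rho_1=o(\hat A)$.

Differentiate the equations $\sum_ia_{ji}x_i=0$ of $\Pi$. This shows that $\omega|_W=P(x)\,d\varphi_1\wedge\dots\wedge d\varphi_r$ for a polynomial $P$ over $k_1$ of degree at most $r$. Hence $v(P(x))=o_v\ge\hat A$.

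Some derivative of $P|_\Pi$ of order at most $r$ is a nonzero constant. So some intermediate derivative $G$ satisfies
$$v(\nabla G)\le\hat A,\qquad v(G)-v(\nabla G)\ge\frac{\hat A}{r+1}.$$
Integral tangent vectors of $Z$ lower $v$ by at most $\rho_1$. By (2.2) there is $\lambda$, with $v(\lambda)=\sigma_v-v(\nabla G)\ge0$, such that
$$v\big(\nabla(f|_\Pi)-\lambda\nabla G\big)\ge\sigma_v+\frac{\hat A}{r+1}-\rho_1\ge\Big(1+\frac1{r+1}-o(1)\Big)\hat A.$$
Add integral multiples of the gradients of the equations of $\Pi$ and apply Lemma 2.2 with $L=0$. The left side is then at most $(1+o(1))\hat A$. This contradiction proves (a).

### Part (b)

Let $\chi\in\operatorname{Bir}X$. Write $\chi$ and $\chi^{-1}$ by forms $\Phi$ and $\Psi$, of degrees $a$ and $b$, without common divisors on $X$.

On a resolution $W$ of $\chi$, let $H'$ be the pullback of $H$ from the target. The class $\alpha=(H')^{n-1}/(db)$ is movable. It satisfies $H\cdot\alpha=1$, $K_W\cdot\alpha<0$ and $H'\cdot\alpha=1/b$. If $b$ were unbounded, $r+1$ independent coordinate functions of the target would contradict (7.1). So $b$ is bounded, and by symmetry so is $a$.

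Identities of degree less than $d$ on $X$ hold on $\mathbb P$. Hence $\Psi(\Phi(x))=G(x)\,x$ for a form $G$ of bounded degree that does not vanish on $X$. So $\Phi$ is a Cremona transformation, and it is an open immersion off $\{G=0\}$. It follows that $f\circ\Phi=fP$, where $\deg P=d(a-1)$ and every prime factor of $P$ divides $G$.

Let $E$ be a prime factor of $P$, of multiplicity $\mu$. The vector $\nabla(f\circ\Phi)=(D\Phi)^{\mathsf T}(\nabla f)(\Phi)$ vanishes to order at least $\mu-1$ along $E$. From
$$D\Psi(\Phi)\,D\Phi=G\cdot I+x\,(\nabla G)^{\mathsf T},$$
the matrix $(D\Phi)^{-1}$ has poles of order at most $2\operatorname{ord}_EG$ along $E$. Since $X$ is smooth, $(\nabla f)(\Phi)$ does not vanish along $E$. Thus $\mu\le3\operatorname{ord}_EG$.

Summing over $E$ gives $d(a-1)\le3\deg G=O(1)$. Hence $a=1$, and $\chi$ is linear. The linear automorphism group of $X$ is finite by the theorem of Matsumura and Monsky. ∎
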